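\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ib}{\bar\imath}
\allowdisplaybreaks

\title{\bfseries Fluctuations of Self-Intersection Numbers on Hyperbolic Surfaces of Finite Area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit law of the self-intersection number of a random closed geodesic of length $\le T$ on every orientable hyperbolic surface of finite area. On a compact surface it is an explicit non-Gaussian law that determines the Laplace spectrum. In the presence of cusps it is Gaussian, at the larger scale $T\sqrt{\log T}$.
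\end{abstract}

\tableofcontents

\section{Introduction}

Fix a connected, orientable, complete hyperbolic surface $X$ of finite area, with genus $g$ and $n$ cusps. Write $\mathcal G_T$ for the set of primitive closed geodesics of length at most $T$, and $N(\gamma)$ for the number of transverse self-intersections of $\gamma$, counted with multiplicity. Put
\[
\kappa:=\frac1{\pi\area(X)}=\frac{1}{2\pi^2(2g-2+n)}.
\]
For compact $X$, Lalley proved that most $\gamma\in\mathcal G_T$ have $N(\gamma)\sim\kappa T^2$, and that $(N(\gamma)-\kappa T^2)/T$ has a limit law \cite{Lal1,Lal3}. His proof does not identify this law. Chas and Lalley point out that it is unknown, and expect that it is not Gaussian \cite{CL}. This paper determines the law and solves the same problem for surfaces with cusps, where both the scale and the type of the law change.

For compact $X$, let $\Lambda_X$ be the multiset consisting of the nonzero Laplace eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$ together with the negative numbers
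\[
-q(q-1)\quad\text{with multiplicity }(2q-1)(2g-2),\qquad q=2,4,6,\dots
\]
For a hyperbolic conjugacy class $P$ of $\pi_1(X)$, let $\ell(P)$ be its length and $\ell_0(P)$ the length of its primitive root. The Euler--Selberg constant of $X$ is
\[
c_X:=\lim_{D\to\infty}\Big(\sum_{\ell(P)\le D}\frac{\ell_0(P)}{e^{\ell(P)}-1}-D\Big).
\]
With independent standard Gaussian variables $\xi_\lambda$, define
\begin{equation}
\Psi_X:=c_X-1+\sum_{\lambda\in\Lambda_X}\frac{\xi_\lambda^2-1}{\lambda}.
\end{equation}
The series converges in $L^2$ by Weyl's law. The symbol $\Rightarrow$ denotes convergence in distribution.

\begin{Thm}\label{thm:main}
Choose $\gamma$ uniformly from $\mathcal G_T$, let $\ell$ be its length, and let $T\to\infty$. If $X$ is compact, then
\begin{equation}\label{eq:compact}
\frac{N(\gamma)-\kappa\ell^2}{2\kappa\ell}\ \Rightarrow\ \Psi_X .
\end{equation}
If $X$ has $n\ge1$ cusps, then
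\begin{equation}\label{eq:cusped}
\frac{N(\gamma)-\kappa\ell^2-2\kappa n\,\ell\log\ell}{4\kappa\,\ell\sqrt{n\log\ell}}\ \Rightarrow\ \mathcal N(0,1).
\end{equation}
In both cases the convergence holds jointly with that of $T-\ell$ to an independent exponential variable $\mathbf e$ of mean $1$.
\end{Thm}

In particular, on a compact surface $(N(\gamma)-\kappa T^2)/T\Rightarrow2\kappa(\Psi_X-\mathbf e)$. The formula for $\Psi_X$ has the following consequences.

\begin{Cor}\label{cor:main}
The law of $\Psi_X$ is not Gaussian, nor is that of $\Psi_X-\mathbf e$, and
\[
\operatorname{Var}\Psi_X=2\sum_{j\ge1}\lambda_j^{-2}+\frac{\pi^2(g-1)}3 .
\]
Two compact hyperbolic surfaces $X,X'$ are isospectral if and only if $\Psi_X$ and $\Psi_{X'}$ have the same law.
\end{Cor}

\paragraph{Idea of the proof.}
Our starting point is the method by which Torkaman \cite{Tor} proves that intersection points do not escape into the cusps. Cusp excursions of winding number $j$ have frequency $O(j^{-2})$, and two excursions of winding numbers $j,j'$ meet at most $2\min(j,j')+2$ times. The series $\sum\min(j,j')/(jj')^2$ converges, so the far ends of the cusps are negligible to first order. The corresponding second moment $\sum\min(j,j')^2/(jj')^2$ diverges logarithmically. We turn both estimates into asymptotics and show that this divergence governs the fluctuations. There are three parts.

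\begin{itemize}
\item \emph{Part 1:} We count the intersections among about $T/B$ independent random geodesic arcs of length $B\approx(\log T)^6$. For compact $X$ we diagonalize the intersection kernel. Each irreducible representation contributes at most one eigenvalue in the limit, and a telescoping sum shows that it equals $4\kappa/\lambda$ (\S\ref{sec:kernel}). With cusps, the kernel is approximated by a sum over pairs of excursions, which satisfies a central limit theorem (\S\ref{sec:exc}).

\item \emph{Part 2:} We couple one long arc with these independent arcs (\S\ref{sec:limit}). For an arc or a closed geodesic $\alpha$ of length $\ell$, let $Z(\alpha)$ be the left side of \eqref{eq:compact} or \eqref{eq:cusped}, according to the case. Let $Z_\infty$ be the right side, and let $m$ be the Liouville probability measure on the unit tangent bundle $T_1(X)$. We obtain:

\begin{Thm}\label{thm:arc}
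Let $\alpha$ be the geodesic arc of length $T$ whose initial vector has law $m$. As $T\to\infty$, the triple $(\dot\alpha(0),\dot\alpha(T),Z(\alpha))$ converges in distribution to $m\otimes m\otimes\operatorname{law}(Z_\infty)$.
\end{Thm}

\item \emph{Part 3:} A small random perturbation of a random closed geodesic is an arc whose density with respect to $m$ depends only on its two end vectors. The independence in Theorem \ref{thm:arc} then yields Theorem \ref{thm:main} (\S\ref{sec:closed}).
\end{itemize}

\paragraph{Remarks.}
\begin{itemize}
\item Viewing $N$ as a degenerate $U$-statistic is Lalley's idea \cite{Lal2,Lal3}. On compact surfaces he also treats random arcs, and obtains the limit as a weak limit of Gaussian quadratic forms. We know of no earlier limit law for $N$ under sampling by hyperbolic length on a surface with cusps.

\item Gaussian limits at the scale $T^{3/2}$ occur for closed geodesics in variable curvature \cite{Lal3} and for sampling by word length \cite{CL}. They come from the linear part of the $U$-statistic, which vanishes here. The Gaussian law in \eqref{eq:cusped} comes from the quadratic part.

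\item Jung and Sardari \cite{JS} used the spectral expansion of an intersection kernel to prove equidistribution on the modular surface. The integral $V_0$ in Lemma \ref{lem:eigen} is the classical variance of the geodesic flow; see \cite{LS}. Trin \cite{Tri} also bounds intersection numbers excursion by excursion.

\item The estimate for pairs of excursions follows Sullivan's use of disjoint horoballs \cite{Sul}. The coupling is a quantitative version of the Bernoulli property \cite{OW}, and Part 3 adapts Margulis' method of counting closed orbits \cite{Mar}.
\end{itemize}

\section{Random arcs}\label{sec:arcs}

Here we fix notation and compute the mean number of self-intersections of a random arc. The constants $C,\eta>0$ and all implied constants depend only on $X$ unless stated otherwise, and may change from line to line. A random variable is $o_P(s_T)$ if its ratio to $s_T$ tends to $0$ in probability. Throughout, $T$ is large and
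\begin{equation}
L=(\log T)^2,\quad B=\lceil\log T\rceil^6,\quad y_0=B^2,\quad y_1=T/B^{12},\quad y_2=T\sqrt{\log T}.
\end{equation}

Write $X=\Gamma\backslash\HH$ and $T_1(X)=\Gamma\backslash G$, where $G=PSL_2(\mathbb R)$. Give $G$ a left-invariant Riemannian metric for which $G\to\HH$ is $1$-Lipschitz. Tildes denote lifts. Right multiplication by $a_t$, $r_\theta$ and $u^\pm_x$ gives the geodesic flow, rotation by the angle $\theta$, and the unit speed horocycle flows, with $a_{-t}u_x^\pm a_t=u^\pm_{xe^{\pm t}}$. Put $\rho(b)f(v)=f(vb)$, and let $L_0^2\subset L^2(m)$ be the functions of mean zero. We say that $f$ has \emph{weight} $j$ if $\rho(r_\theta)f=e^{\mathrm ij\theta}f$.

We use two standard consequences of the spectral gap. If $f,f'\in L^2_0$ each have a weight, then, uniformly in the weights \cite{CHH},
\begin{equation}\label{eq:decay}
|\langle\rho(a_t)f,f'\rangle|\le Ce^{-\eta|t|}\|f\|_2\|f'\|_2 .
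\end{equation}
Summing over weights gives the same bound for general $f,f'\in L_0^2$, with the Sobolev norm $H^1$ in place of $L^2$. The prime geodesic theorem \cite[Ch.~10]{Iwa} gives
\begin{equation}\label{eq:pgt}
\sum_{\ell(P)\le t}\ell_0(P)=e^t+O(e^{(1-\eta)t}).
\end{equation}

Normalize each cusp so that its stabilizer is generated by $z\mapsto z+1$. The regions $\operatorname{Im}z>1$ project to disjoint embedded cusp neighborhoods. The \emph{height} $\hgt$ equals $\operatorname{Im}z$ on these neighborhoods and $1$ elsewhere. Its logarithm is $1$-Lipschitz, and $\area\{\hgt>y\}=n/y$ for $y\ge1$. For $x,z\in\HH$ and $r\ge 0$ we have
\begin{equation}\label{eq:orbit}
\#\{h\in\Gamma:d(z,hx)\le r\}\le Ce^r\hgt(x),\qquad \min_{h\ne1}d(x,hx)\ge\frac1{C\hgt(x)}.
\end{equation}
These follow from the description of the cusps, after covering a ball of radius $r$ by $O(e^r)$ unit balls.

All arcs are geodesic and have unit speed. An arc is \emph{random} if its initial vector has law $m$. A random arc of length $t\ge1$ exceeds height $y$ with probability $O(t/y)$. A \emph{crossing} of $\alpha$ and $\beta$ is a pair of times at which they meet transversely. Let $i(\alpha,\beta)$ be the number of crossings, and $i^y(\alpha,\beta)$ the number at height at most $y$. Thus $N(\alpha)=i(\alpha,\alpha)/2$. By \eqref{eq:orbit},
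\begin{equation}\label{eq:unit}
i(\alpha,\beta)\le C\hgt(x)\quad\text{if $\alpha,\beta$ have length at most $1$ and $x$ lies on either arc.}
\end{equation}
For arcs of lengths $a$ and $b$, define
\[
\bar N(\alpha)=N(\alpha)-\kappa a^2,\qquad \ib(\alpha,\beta)=i(\alpha,\beta)-2\kappa ab.
\]

For a function $F$ of two independent variables, let $F^\circ=F-\E_1F-\E_2F+\E F$, where $\E_1,\E_2$ integrate out the first and the second variable. The map $F\mapsto F^\circ$ is an orthogonal projection. When such centered functions are evaluated on pairs from an independent family, the terms belonging to different unordered pairs are orthogonal.

Crofton's formula says that, for fixed $v$, the map $(s,\theta,t)\mapsto va_sr_\theta a_{-t}$ pulls $m$ back to
\begin{equation}\label{eq:crofton}
\tfrac\kappa2|\sin\theta|\,ds\,d\theta\,dt,\qquad 0\le\theta<2\pi.
\end{equation}
So for fixed $\alpha$ and random $\beta$, the mean of $i^y(\alpha,\beta)$ is $2\kappa b$ times the length of $\alpha$ below height $y$. For independent random arcs it follows that
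\begin{equation}\label{eq:center}
\ib(\alpha,\beta)=(i^y)^\circ(\alpha,\beta)+O(ab/y)\quad\text{whenever both arcs stay below height $y$.}
\end{equation}
On a compact surface, $\ib=i^\circ$.

\begin{Lemma}\label{lem:stable}
Let $\alpha,\beta$ be arcs in $\HH$ such that each endpoint of either arc is at distance more than $2\epsilon$ from the other arc. Moving the four endpoints by at most $\epsilon$ does not change whether the arcs cross.
\end{Lemma}

\begin{proof}
Move the endpoints along geodesics. By convexity of the distance, each arc stays in the $\epsilon$-neighborhood of its original position, so no endpoint ever lies on the other arc. At each moment the arcs are therefore disjoint or cross at interior points. Both conditions are open.
\end{proof}

An \emph{excursion} of a complete geodesic is a maximal time interval on which $\hgt>y_0$. Let $N^*(\alpha)$ count the self-intersections of $\alpha$ whose two times do not lie in one and the same excursion. For compact $X$ we have $N^*=N$.

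\begin{Lemma}\label{lem:mean}
For a random arc $\alpha$ of length $t\ge1$,
\[
\E N^*(\alpha)=\kappa t^2+\begin{cases}2\kappa(c_X-1)t+O(1)&\text{if }n=0,\\ O(t\log y_0)&\text{if }n\ge1.\end{cases}
\]
\end{Lemma}

\begin{proof}
A self-intersection corresponds to a unique $h\in\Gamma\setminus\{1\}$ such that $\tilde\alpha$ passes through a point $x$ and later through $hx$. Put $u=d(x,hx)$, and let $\theta\in[0,\pi]$ be the angle between the initial and final vectors of the resulting loop in $X$.

A normal Jacobi field $J$ satisfies $J'(0)=(J(u)-J(0)\cosh u)/\sinh u$. So the Liouville form on the space of lines is $dJ(0)\wedge dJ(u)/\sinh u$. As $x$ varies, $dJ(0)$ and $dJ(u)$ are unit covectors at $x$ that make the angle $\theta$. The time of passage through $x$ ranges over an interval of length $(t-u)_+$. Unfolding, we find that the conjugacy class of $h$ contributes
\begin{equation}\label{eq:rice}
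\frac\kappa2\int_{\Gamma_h\backslash\HH}(t-u)_+\frac{\sin\theta}{\sinh u}\,dx
\end{equation}
to $\E N(\alpha)$, where $\Gamma_h$ is the centralizer of $h$. The first variation formula gives $|\nabla u|=2\sin(\theta/2)$.

Let $h$ be hyperbolic, with lengths $\ell$ and $\ell_0$. At distance $r$ from its axis, $\sinh(u/2)=\cosh r\sinh(\ell/2)$, and hence $\cos(\theta/2)=\cosh(\ell/2)/\cosh(u/2)$. The area element, counting both sides of the axis, is $2\ell_0\cosh r\,dr$, and $\sin\theta\,dr=\cos(\theta/2)\,du$. Therefore the hyperbolic classes together contribute $\int_0^t(t-u)p(u)\,du$, where
\[
p(u)=\frac{\kappa\,\psi(u)}{2\cosh^2(u/2)},\qquad \psi(u)=\sum_{\ell(P)\le u}\ell_0(P)\coth\frac{\ell(P)}2 .
\]
By \eqref{eq:pgt}, $p(u)=2\kappa+O(e^{-\eta u})$. Moreover,
\[
\int_0^Dp(u)\,du=2\kappa\sum_{\ell(P)\le D}\frac{\ell_0(P)}{e^{\ell(P)}-1}-\kappa\,\psi(D)\Big(1-\tanh\frac D2\Big).
\]
Thus $\int_0^\infty(p-2\kappa)=2\kappa(c_X-1)$, and the hyperbolic contribution is $\kappa t^2+2\kappa(c_X-1)t+O(1)$.

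The parabolic classes of a cusp are $z\mapsto z+j$ with $j\ne0$. At $\operatorname{Im}z=y$ we have $\sinh(u/2)=|j|/(2y)$ and $\sin(\theta/2)=\tanh(u/2)$, so $\sin\theta/\sinh u=(1+j^2/4y^2)^{-3/2}$. The sum over $j\neq 0$ is $O(\min(y,y^3))$. In \eqref{eq:rice}, only the region $y\le y_0$ contributes to $N^*$. The parabolic contribution is therefore at most $Ct\int_0^{y_0}\min(y,y^3)y^{-2}dy=O(t\log y_0)$.
\end{proof}

\section{Intersection kernel}\label{sec:kernel}

This section regards the intersection number of two independent random arcs as a kernel on $T_1(X)\times T_1(X)$. We bound its variance on every $X$, and we prove the following limit law.

\begin{Prop}\label{prop:compact}
Suppose that $X$ is compact. Let $\alpha_1,\dots,\alpha_k$ be independent random arcs of length $B$, where $k\sim T/B$. Then
\[
\frac1{2\kappa T}\sum_{j<l}\ib(\alpha_j,\alpha_l)\ \Rightarrow\ \sum_{\lambda\in\Lambda_X}\frac{\xi_\lambda^2-1}\lambda .
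\]
\end{Prop}

Cusps are allowed in the next two lemmas.

\begin{Lemma}\label{lem:sum}
Let $F=F^\circ\in L^2(m\otimes m)$ satisfy $\|F\|_2^2\le M_0\le M$ and
\begin{equation}\label{eq:modulus}
\|F(\cdot\, r_\theta,\cdot)-F\|_2^2+\|F(\cdot,\cdot\, r_\theta)-F\|_2^2\le M|\theta|\quad\text{for all }\theta .
\end{equation}
If $I,I'\subset\mathbb R$ are finite $\frac12$-separated sets, then
\[
\Big\|\sum_{s\in I,\,t\in I'}F(\cdot\, a_s,\cdot\, a_t)\Big\|_2^2\le C\,|I|\,|I'|\,M_0\Big(1+\log\frac M{M_0}\Big)^2 .
\]
\end{Lemma}

\begin{proof}
We estimate $c(s,t)=\langle F(\cdot\, a_s,\cdot\, a_t),F\rangle$. By symmetry, assume $|s|\ge|t|$, and decompose $F$ by weight in the first variable. Averaging \eqref{eq:modulus} over $\theta\in[0,2/J]$ shows that the part with weights $|j|>J$ has squared norm at most $M/J$. The flow in the second variable is unitary and preserves this decomposition. Also, \eqref{eq:decay} extends to functions with values in a Hilbert space, by Cauchy--Schwarz. Hence $|c(s,t)|\le CM(Je^{-\eta|s|}+J^{-1/2})$ for all $J\ge1$. Taking $J=e^{\eta|s|/2}$ and decreasing $\eta$ gives
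\[
|c(s,t)|\le\min\big(M_0,\ CMe^{-\eta\max(|s|,|t|)}\big).
\]
Now expand the square and sum this bound.
\end{proof}

\begin{Lemma}\label{lem:var}
For independent random arcs of lengths $a,b\ge1$ and for $y\ge3$, we have
\[
\|(i^y)^\circ\|_2^2\le Cab\log^3y.
\]
For arcs of length at most $1$, the kernel $(i^y)^\circ$ satisfies the hypotheses of Lemma \ref{lem:sum} with $M_0=C\log y$ and $M=Cy$.
\end{Lemma}

\begin{proof}
The first statement follows from the second, by cutting each arc into equal pieces of length between $\frac12$ and $1$. So let $\alpha,\beta$ have length at most $1$. By \eqref{eq:unit}, $i^y\le C\min(\hgt\alpha(0),y)$. Together with Crofton's formula, this gives
\[
\E(i^y)^2\le C\,\E\min(\hgt\alpha(0),y)\le C\log y .
\]

Let $\alpha'$ be obtained by rotating the initial vector of $\alpha$ by $\theta$. Let $J,J'$ be the sets of times at which $\alpha,\alpha'$ have height at most $y$. If $t\in J\triangle J'$, then $\alpha(t)$ is within $C|\theta|$ of a horocycle of height $y$. So $J\triangle J'$ has mean length $O(|\theta|)$, and the mean number of crossings of $\alpha'$ with $\beta$ at these times is $O(|\theta|)$.

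The set $J$ consists of at most two intervals. On each of them, Lemma \ref{lem:stable} shows that $\tilde\alpha$ and $\tilde\alpha'$ cross the same lifts of $\beta$, except when an endpoint of one arc is within $C|\theta|$ of the other. The initial vectors of the exceptional lifts lie in a subset of $G$ of Haar measure $O(|\theta|)$. Hence $\E|i^y(\alpha,\beta)-i^y(\alpha',\beta)|\le C|\theta|$. Since $i^y\le Cy$, the kernel $i^y$ satisfies \eqref{eq:modulus} with $M=Cy$. Centering commutes with rotations and does not increase norms.
\end{proof}

For the rest of this section $X$ is compact. Let $\mathcal K_B$ be the operator on $L^2_0$ whose kernel is $\ib/B$, for arcs of length $B$. By \eqref{eq:crofton},
\begin{equation}\label{eq:factor}
\mathcal K_B=\frac1BS_BKS_B^*,\qquad S_B=\int_0^B\rho(a_t)\,dt,\qquad K=\frac\kappa2\int_0^{2\pi}|\sin\theta|\,\rho(r_\theta)\,d\theta .
\end{equation}
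The operator $K$ acts on weight $j$ as $2\kappa/(1-j^2)$ if $j$ is even, and as $0$ if $j$ is odd.

We recall the decomposition of $L_0^2$ into irreducible summands \cite{GGP}. Each summand has a Casimir parameter $\lambda$ and an orthonormal basis of smooth vectors $e_j$ of weight $j$. The summands are as follows.
\begin{itemize}
\item Each nonzero Laplace eigenvalue $\lambda$ gives one summand. Here $j$ runs over $\mathbb Z$, and $e_0$ is a real eigenfunction. We put $e_*=e_0$.
\item For each $q\ge1$ there are summands with $\lambda=-q(q-1)$ and $j\ge q$. Their number is the dimension of the space of holomorphic $q$-differentials, which is $(2q-1)(g-1)$ for $q\ge2$. We put $e_*=e_q$.
\item The remaining summands are the complex conjugates of the preceding ones, with the conjugate vectors $e_*$.
\end{itemize}
In the first two cases the phases can be chosen so that the generator $\mathcal X$ of the geodesic flow satisfies
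\begin{equation}\label{eq:ladder}
2\mathcal Xe_j=b_je_{j+1}-b_{j-1}e_{j-1},\qquad b_j=\sqrt{\lambda+j(j+1)} .
\end{equation}
Note that $\Lambda_X$ lists the parameters of all the summands except those with $q$ odd.

\begin{Lemma}\label{lem:eigen}
Fix a summand and let $B\to\infty$. If $q$ is odd, the restriction of $\mathcal K_B$ to the summand tends to $0$ in Hilbert--Schmidt norm. On every other summand, the restriction differs by $o(1)$ in this norm from $4\kappa/\lambda$ times the orthogonal projection onto $\mathbb C\, S_Be_*$, and $\|S_Be_*\|_2^2/B$ has a positive limit.
\end{Lemma}

\begin{proof}
By conjugation it suffices to treat the first two types. Put $f_j=B^{-1/2}S_Be_j$. By \eqref{eq:factor}, the restriction has kernel
\[
2\kappa\sum_{j\text{ even}}\frac{f_j\otimes\bar f_j}{1-j^2}.
\]
By \eqref{eq:decay}, $\|f_j\|_2\le C$ uniformly in $j$ and $B$, and
\[
\|f_j\|_2^2\to V_j:=\int_{\mathbb R}\langle\rho(a_t)e_j,e_j\rangle\,dt.
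\]
Since $\|S_B\mathcal Xe_{j+1}\|_2\le2$, equation \eqref{eq:ladder} gives
\begin{equation}\label{eq:rec}
\|b_{j+1}f_{j+2}-b_jf_j\|_2\to0,\qquad b_{j+1}^2V_{j+2}=b_j^2V_j .
\end{equation}
If $q$ is odd, then $2\mathcal Xe_q=b_qe_{q+1}$ gives $f_{q+1}\to0$. So $f_j\to0$ for all even $j$, and dominated convergence finishes this case.

In the other cases, each even $f_j$ is a fixed multiple of $B^{-1/2}S_Be_*$ up to $o(1)$. By dominated convergence, it remains to show that the even $V_j$ are positive and that
\begin{equation}\label{eq:tele}
\sum_{j\text{ even}}\frac{V_j}{1-j^2}=\frac2\lambda .
\end{equation}
We have the identity
\[
\frac{2\lambda V_j}{1-j^2}=\frac{b_j^2V_j}{j+1}-\frac{b_{j-1}^2V_j}{j-1},
\]
and by \eqref{eq:rec} the sum of the right side over even $j$ telescopes. Each infinite end contributes $\lim|j|V_j$. The end $j=q$ contributes nothing, because $b_{q-1}=0$.

For a Laplace eigenvalue, write $\lambda=s(1-s)$ with $0<\operatorname{Re}s<1$. The matrix coefficient of $e_0$ is $\frac1\pi\int_0^\pi(\cosh t+\sinh t\cos\theta)^{-s}d\theta$. The expression in parentheses equals $\sin\theta\cosh(t+t_\theta)$ for a suitable $t_\theta$. Hence
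\[
V_0=\frac1\pi\int_0^\pi(\sin\theta)^{-s}d\theta\int_{\mathbb R}(\cosh t)^{-s}dt .
\]
Evaluating these beta integrals and using \eqref{eq:rec}, we get for $l\ge0$
\[
V_{\pm2l}=\frac{\Gamma(l+\frac s2)\,\Gamma(l+\frac{1-s}2)}{\Gamma(l+\frac{1+s}2)\,\Gamma(l+1-\frac s2)}>0 .
\]
This is asymptotic to $1/l$, so each of the two ends contributes $2$.

For even $q$, the matrix coefficient of $e_q$ is $\cosh(t/2)^{-2q}$. In the same way,
\[
V_{q+2l}=\frac{2\,\Gamma(q+l)\,\Gamma(l+\frac12)}{\Gamma(q+l+\frac12)\,\Gamma(l+1)}\sim\frac2l ,
\]
so the single infinite end contributes $4$. This proves \eqref{eq:tele} in both cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
Take a finite set of summands that is closed under conjugation. Let $\Lambda'$ be the corresponding part of $\Lambda_X$, and let $\Pi$ be the projection onto the sum of all the other summands. Let $F$ be the kernel of $\Pi\mathcal K_1$. The operator $\Pi$ commutes with $\rho$. So $F$ satisfies \eqref{eq:modulus} with $M=C$ by Lemma \ref{lem:var}, and the kernel of $\Pi\mathcal K_B$ is
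\[
\frac1B\sum_{s,t=0}^{B-1}F(\cdot\, a_s,\cdot\, a_t).
\]
As the finite set grows, $\|F\|_2\to0$. Given $\epsilon>0$, Lemma \ref{lem:sum} therefore shows that $\Pi\mathcal K_B$ has Hilbert--Schmidt norm at most $\epsilon$ for all $B$, once the set is large enough.

Apply Lemma \ref{lem:eigen} to the chosen summands. For a pair of conjugate summands, replace the unit vectors $f,\bar f$ by $\sqrt2\operatorname{Re}f$ and $\sqrt2\operatorname{Im}f$. We obtain
\[
\frac{\ib}B=\sum_{\lambda\in\Lambda'}\frac{4\kappa}\lambda\,\phi_\lambda\otimes\phi_\lambda+F_B,\qquad F_B=F_B^\circ,\qquad\limsup_{B\to\infty}\|F_B\|_2\le\epsilon .
\]
The functions $\phi_\lambda$ depend on $B$. They are real and orthonormal, have mean zero, and satisfy $\|\phi_\lambda\|_\infty=O_\lambda(\sqrt B)=o(\sqrt k)$. If $v_j$ is the initial vector of $\alpha_j$, then
\begin{multline*}
\frac1{2\kappa kB}\sum_{j<l}\ib(\alpha_j,\alpha_l)=\sum_{\lambda\in\Lambda'}\frac1\lambda\bigg[\Big(\frac1{\sqrt k}\sum_j\phi_\lambda(v_j)\Big)^2-\frac1k\sum_j\phi_\lambda(v_j)^2\bigg]\\
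+\frac1{2\kappa k}\sum_{j<l}F_B(v_j,v_l).
\end{multline*}
By Lindeberg's theorem and Chebyshev's inequality, the brackets converge jointly to the variables $\xi_\lambda^2-1$. By orthogonality, the last term has $L^2$ norm at most $C\epsilon+o(1)$. Let $\epsilon\to0$ and let $\Lambda'$ exhaust $\Lambda_X$.
\end{proof}

\section{Excursions}\label{sec:exc}

We next prove the counterpart of Proposition \ref{prop:compact} for surfaces with cusps, and we estimate the self-intersections of the individual arcs. Put
\[
(\mu_T,s_T)=\begin{cases}\big(2\kappa(c_X-1),\ 2\kappa T\big)&\text{if }n=0,\\[2pt] \big(2\kappa n\log T,\ 4\kappa T\sqrt{n\log T}\big)&\text{if }n\ge1.\end{cases}
\]

\begin{Prop}\label{prop:cusp}
Suppose that $n\ge1$. Let $\alpha_1,\dots,\alpha_k$ be independent random arcs of length $B$, where $k\sim T/B$. Then
\[
\frac1{s_T}\sum_{j<l}\ib(\alpha_j,\alpha_l)\ \Rightarrow\ \mathcal N(0,1).
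\]
\end{Prop}

\begin{Prop}\label{prop:diag}
Let $n\ge0$. Let $\alpha_1,\dots,\alpha_k$ be independent random arcs of length $t$, where $1\le t\le B$ and $k\le2T/B$. Then
\[
\sum_j\bar N(\alpha_j)=kt\mu_T+o_P(s_T).
\]
\end{Prop}

Almost surely, every excursion lifts in its cusp coordinate to the top of a Euclidean semicircle. Its \emph{height} is the radius $R>y_0$, and its winding number is about $2\sqrt{R^2-y_0^2}$. Its duration is at most $2\log R$.

Let $\alpha$ be a random arc of length $t\le B$, extended to a complete geodesic. For $y\ge y_0$, we count three kinds of excursions of height greater than $y$:
\begin{itemize}
\item $\nu_\alpha^p(y)$ counts those in the cusp $p$ whose midpoint lies in $[0,t]$;
\item $\nu_\alpha^+(y)$ counts those, in any cusp, that meet $[0,t]$;
\item $\nu_\alpha^\partial(y)\le2$ counts those, in any cusp, that contain $0$ or $t$.
\end{itemize}

\begin{Lemma}\label{lem:freq}
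We have $\E\nu^p_\alpha(y)=\kappa t/y$ and $\E\nu_\alpha^\partial(y)\le C\log y/y$. For $y,y'\ge y_0$, the mean number of ordered pairs of distinct excursions that meet $[0,t]$ and have heights greater than $y$ and $y'$, respectively, is at most
\begin{equation}\label{eq:pairs}
\frac{CB\,(B+\log(yy'))}{yy'} .
\end{equation}
In particular, $\E\,\nu_\alpha^+(y)^2\le CB/y$ for $y_0\le y\le y_2$.
\end{Lemma}

\begin{proof}
A vector with a marked excursion in the cusp $p$ is described by the forward endpoint $\zeta\in\mathbb R/\mathbb Z$ of the semicircle, its direction (left or right), its radius $R$, and the time $\tau$ of the midpoint. In these coordinates $m$ becomes $\frac\kappa2R^{-2}\,d\zeta\,dR\,d\tau$ for each direction. Integration gives the first two statements.

For \eqref{eq:pairs}, we may assume by symmetry that the earlier excursion is the one of height greater than $y$, and we mark it. The conditions on this excursion involve only $(R,\tau)$ and have total mass at most $C(B+\log y)/y$. So it is enough to show that the later excursion confines $\zeta$ to a set of measure $O(B/y')$.

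The later excursion lies in a lift of a cusp neighborhood $\{\hgt>1\}$. This lift is a Euclidean disc of some diameter $D\le1$, tangent to $\mathbb R$ at a point $z$. The later excursion begins at most $B$ units of time after the marked one ends, so $D\ge e^{-B}$. It enters the smaller disc of diameter $D/y'$ tangent at $z$. On the descending half of the semicircle, the horizontal distance to $\zeta$ is at most the imaginary part. Hence $|\zeta-z|\le2D/y'$.

The larger discs are disjoint, so modulo $\mathbb Z$ there are $O(e^j)$ of them with $e^{-j-1}<D\le e^{-j}$. Summing over $0\le j\le B$ bounds the measure of the possible $\zeta$ by $CB/y'$.
\end{proof}

The next lemma is a two-sided form of the intersection bound for excursions in \cite[\S4]{Tor}.

\begin{Lemma}\label{lem:cross}
Let $y\ge y_0$. Two excursions in the same cusp, of heights $R\le R'$, have $4\sqrt{(R^2-y^2)_+}+O(1)$ crossings above height $y$. An excursion of height $R$ has $2\sqrt{R^2-y_0^2}+O(1)$ self-intersections.
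\end{Lemma}

\begin{proof}
Assume $R>y$. The parts of the two semicircles above the line $\operatorname{Im}z=y$ have half-widths $r=\sqrt{R^2-y^2}$ and $r'\ge r$. Two such arcs cross at most once, so they cross exactly when their endpoints interlace. Let $x$ be the difference of their centers. The crossings in $X$ correspond to the integers $j$ with $r'-r<|x+j|<r'+r$, and there are $4r+O(1)$ of these. Self-intersections correspond to the integers $0<j<2\sqrt{R^2-y_0^2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cusp}]
For independent random arcs $\alpha,\beta$ of length $B$ and for $r=1,2$, define
\[
Q_r(\alpha,\beta)=4\sum_p\int_{y_0}^{y_r}\nu_\alpha^p(y)\,\nu_\beta^p(y)\,dy .
\]
We first reduce the problem to the kernel $H=Q_1^\circ$.

Consider an excursion contained in $\alpha$ and one contained in $\beta$, in the same cusp and with smaller height $R$. This pair contributes $4(\min(R,y_2)-y_0)$ to $Q_2$. By Lemma \ref{lem:cross}, it contributes the same amount to $i^{y_2}-i^{y_0}$, up to $O(y_0+y_2\mathbf 1_{R>y_2})$. If an excursion is only partly contained in its arc, we use the count for the complete excursions as an upper bound. This gives
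\[
|i^{y_2}-i^{y_0}-Q_2|\le C\sum_{y\in\{y_0,y_2\}}y\,\nu^+_\alpha(y)\nu_\beta^+(y)+C\int_{y_0}^{y_2}\big(\nu_\alpha^\partial\nu_\beta^++\nu_\alpha^+\nu_\beta^\partial\big)\,dy .
\]
By independence, Lemma \ref{lem:freq} and Minkowski's inequality, the right side has $L^2$ norm at most $CB+C\sqrt B\log^{3/2}T=O(B)$. By Lemma \ref{lem:var}, $\|(i^{y_0})^\circ\|_2\le CB(\log\log T)^{3/2}$.

For $y,y'\in[y_0,y_2]$, Lemma \ref{lem:freq} and the choice $y_0=B^2$ give
\begin{equation}\label{eq:cov}
\operatorname{Cov}\big(\nu_\alpha^p(y),\nu_\alpha^{p'}(y')\big)=\frac{\delta_{pp'}\kappa B}{\max(y,y')}+O\Big(\frac{B^2}{yy'}\Big)=\frac{\delta_{pp'}\kappa B+O(1)}{\max(y,y')} .
\end{equation}
Centering $Q_r$ amounts to centering each factor $\nu^p$. So $\|Q_r^\circ\|_2^2$ is $16$ times the integral of the square of \eqref{eq:cov} over $[y_0,y_r]^2$, summed over $p,p'$. The same holds for $(Q_2-Q_1)^\circ$ and the square $[y_1,y_2]^2$. Since
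\[
\iint_{[a,b]^2}\frac{dy\,dy'}{\max(y,y')^2}=2\log\frac ba+O(1),
\]
we get
\begin{equation}\label{eq:Hnorm}
\|H\|_2^2\sim32\,n\kappa^2B^2\log T,\qquad\|(Q_2-Q_1)^\circ\|_2^2\le CB^2\log\log T .
\end{equation}
Altogether, $\|(i^{y_2})^\circ-H\|_2=o(B\sqrt{\log T})$. With probability $1-O(T/y_2)$, all the $\alpha_j$ stay below height $y_2$. By \eqref{eq:center} and orthogonality,
\[
\sum_{j<l}\ib(\alpha_j,\alpha_l)=U+o_P(s_T),\qquad U:=\sum_{j<l}H_{jl},\quad H_{jl}:=H(\alpha_j,\alpha_l).
\]
By \eqref{eq:Hnorm}, $\E U^2\sim s_T^2$.

We now use de Jong's theorem \cite{dJ}. For symmetric kernels $H=H^\circ$, which may depend on $k$, evaluated on $k\to\infty$ independent identically distributed variables, it says that $\E U^4/(\E U^2)^2\to3$ implies $U/\|U\|_2\Rightarrow\mathcal N(0,1)$.

Expand $\E U^4$ as a sum over multigraphs with four edges. Graphs with a vertex of degree one contribute zero. Pairs of disjoint double edges contribute $(3+o(1))(\E U^2)^2$. The other graphs are a quadruple edge, two adjacent double edges, a triangle with one edge doubled, and a $4$-cycle. By Cauchy--Schwarz, $|\E H_{12}^2H_{13}H_{23}|\le\E H_{12}^2H_{13}^2$. So it remains to prove that
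\begin{equation}\label{eq:four}
k^{-2}\,\E H_{12}^4+k^{-1}\,\E H_{12}^2H_{13}^2+\operatorname{tr}\mathcal H^4=o(\|H\|_2^4),
\end{equation}
where $\mathcal H$ is the operator with kernel $H$.

The nonzero eigenvalues of $\mathcal H/4$ are those of the covariance operator \eqref{eq:cov} on $n$ copies of $L^2[y_0,y_1]$. The kernel $1/\max(y,y')$ defines a bounded operator on $L^2(0,\infty)$, by Schur's test with the function $y^{-1/2}$. Hence $\|\mathcal H\|_{\rm op}\le CB$, and
\[
\operatorname{tr}\mathcal H^4\le CB^2\|H\|_2^2=O(\|H\|_2^4/\log T).
\]

Let $M_\alpha$ be the largest value of $\min(R,y_1)$ over the excursions with midpoint in $\alpha$, or $0$ if there are none. There are $O(B)$ such excursions, so $Q_1\le CB^2\min(M_\alpha,M_\beta)$. Also $\PP(M_\alpha>y)\le CB/y$. It follows that
\[
\E Q_1^4\le CB^{10}y_1^2,\qquad \E_2Q_1^2\le CB^5M_\alpha,\qquad\E(\E_2Q_1^2)^2\le CB^{11}y_1 .
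\]
The operators $\E_1,\E_2$ are contractions for the $L^4$ norm and for the mixed norm $(\E(\E_2F^2)^2)^{1/4}$. So the first and third bounds also hold for $H$. Since $y_1=T/B^{12}$, the first two terms of \eqref{eq:four} are $O(1)$. This proves \eqref{eq:four}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diag}]
Let $R_2$ be the second largest height of an excursion meeting $\alpha$, or $0$ if there are fewer than two. Every self-intersection counted by $N^*$ has height at most $\max(y_0,R_2)$. Cutting $\alpha$ into pieces of length at most $1$ and using \eqref{eq:unit}, we get $N^*(\alpha)\le CB^2(y_0+R_2)$. By \eqref{eq:pairs}, $\PP(R_2>y)\le CB(B+\log y)/y^2$ for $y\ge y_0$. Thus $\E N^*(\alpha)^{3/2}\le B^C$.

Independent centered variables satisfy $\E|\sum W_j|^{3/2}\le2\sum\E|W_j|^{3/2}$ \cite{vBE}. Since $k^{2/3}B^C=o(T)$, we conclude that
\[
\sum_jN^*(\alpha_j)=k\,\E N^*(\alpha)+o_P(T).
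\]
If $n=0$, Lemma \ref{lem:mean} finishes the proof. If $n\ge1$, it gives $\sum_j(N^*(\alpha_j)-\kappa t^2)=o_P(s_T)$, and it remains to estimate $N-N^*$.

With probability $1-O(T/y_2)$ we have $\nu^+_{\alpha_j}(y_2)=0$ for all $j$. In that case Lemma \ref{lem:cross} gives
\[
N(\alpha_j)-N^*(\alpha_j)=2\sum_p\int_{y_0}^{y_2}\nu^p_{\alpha_j}\,dy+O\Big(y_0\,\nu_{\alpha_j}^+(y_0)+\int_{y_0}^{y_2}\nu_{\alpha_j}^\partial\,dy\Big).
\]
Sum over $j$ and use Lemma \ref{lem:freq}. The error terms have total mean $O(kB)=O(T)$. The main terms have total mean
\[
2\kappa nkt\log(y_2/y_0)=kt\mu_T+O(T\log\log T).
\]
The standard deviation of their sum is at most $C\sqrt k\int_{y_0}^{y_2}\sqrt{B/y}\,dy\le C\sqrt{Ty_2}=o(s_T)$.
\end{proof}

\section{Limit laws}\label{sec:limit}

We now prove Theorem \ref{thm:arc}. The following coupling lets us replace well separated parts of one geodesic by independent arcs.

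\begin{Prop}\label{prop:couple}
Let $I_1,\dots,I_k\subset[0,T]$ be compact intervals, possibly points, at mutual distance at least $L$. Cut each of them into at most two pieces. A vector $v$ of law $m$ can be coupled with independent vectors $v_1,\dots,v_k$ of law $m$ so that the following holds with probability $1-o(1)$, uniformly in the intervals:
\begin{enumerate}
\item $d(va_t,v_ja_t)\le T^{-10}$ for all $j$ and all $t\in I_j$;
\item the self-intersection numbers and mutual intersection numbers of the pieces are unchanged when the geodesic of $v$ is replaced on each $I_j$ by that of $v_j$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $\delta=T^{-20}$. We first decouple the times $t\le0$ from the times $t\ge L$. Let
\[
D_\delta=\{u_x^+a_{L+s}u_y^-:\ |x|,|s|,|y|\le\delta\}.
\]
Haar measure in these coordinates is proportional to $e^sdx\,ds\,dy$. Choose $b=u_x^+a_{L+s}u_y^-$ from normalized Haar measure on $D_\delta$, and choose $v'$ independently with law $m$. Put $v=v'u_x^+$ and $v''=v'ba_{-L}$. Then $v$ has law $m$, and
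\[
va_t=v'a_t\,u^+_{xe^t},\qquad v''a_t=va_t\,a_su^-_{ye^{L-t}} .
\]
So the lifted orbit of $v$ is $O(\delta)$-close to that of $v'$ for $t\le0$, and to that of $v''$ for $t\ge L$.

We claim that the law of $(v',v'b)$, and hence that of $(v',v'')$, is within $O(\delta)$ of $m\otimes m$ in total variation. If $d(c,1)\le\delta^2$, then $cu_x^+=u^+_{x'}a_{s'}u^-_{y'}$ with $x'-x,s',y'=O(\delta^2)$. Moving $u^-_{y'}$ to the right of $a_{L+s}$ contracts it. So $cD_\delta\subset D_{\delta+C\delta^2}$, and likewise $D_\delta c\subset D_{\delta+C\delta^2}$. Let $c_1,c_2$ be independent, with a smooth symmetric bump density of radius $\delta^2$ about $1$. Replacing $b$ by $c_1bc_2$ then changes its law by $O(\delta)$ in total variation.

Let $f_z$ be the density of $zc_1$ with respect to $m$. Given $b$, the pair $(v',v'c_1bc_2)$ has density $\langle\rho(b)f_{z'},f_z\rangle$ at $(z,z')$. If $z,z'$ have height at most $1/\delta$, then $f_z,f_{z'}$ have $H^1$ norm at most $\delta^{-C}$. By the Sobolev form of \eqref{eq:decay}, the density there is
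\[
1+O(\delta^{-C}e^{-\eta L})=1+O(\delta).
\]
The other pairs $(z,z')$ have $m\otimes m$-measure $O(\delta)$. This proves the claim.

Number the intervals from left to right. On $T_1(X)^k$ use the metric
\[
\min\Big(1,\ \max_j\ \inf_{\text{lifts}}\ \max_{t\in I_j}d(\tilde w_ja_t,\tilde w_j'a_t)\Big).
\]
Let $\omega_j$ be the law of $(v_1,\dots,v_{j-1},v_j,v_j,\dots,v_j)$. The construction above, shifted to the gap after $I_j$, shows that the Wasserstein distance between $\omega_j$ and $\omega_{j+1}$ is $O(\delta)$. So the distance between $\omega_1$ and $\omega_k$ is $O(T\delta)$. Markov's inequality gives (1) for suitable lifts.

For (2), put $\epsilon=T^{-10}$, and let $\tilde\alpha$ be the lifted arc of $v$ over $[0,T]$. Let $x$ be one of the $O(T)$ endpoints of the pieces. Its height exceeds $T^2$ with probability $O(T^{-2})$. Given $x$, the direction of $\tilde\alpha$ at $x$ is uniform. So if $\hgt(x)\le T^2$, then by \eqref{eq:orbit} the probability that $\tilde\alpha$ passes within $2\epsilon$ of some $hx$ with $h\ne1$ is at most
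\[
\sum_{0<d(x,hx)\le T+1}\frac{C\epsilon}{\sinh d(x,hx)}\le C\epsilon T^4 .
\]
Hence, with probability $1-o(1)$, this happens for no endpoint. Lemma \ref{lem:stable} then preserves the crossings between any piece and the $h$-translate of any piece, for all $h\ne1$. For $h=1$ there are no crossings in either configuration, since two pieces are either collinear or far apart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arc}]
Let $k=\lfloor(T-L)/(B+L)\rfloor$. Divide $[0,T]$ into $k+1$ gaps of a common length in $[L,2L]$, alternating with $k$ blocks of length $B$. Let $\mathcal S$, $\mathcal B$, $\mathcal B_1$ and $\mathcal B_2$ be the parts of $\alpha$ over the gaps, the blocks, the first halves of the blocks, and their second halves. Extending $\bar N$ and $\ib$ to unions of arcs, we have almost surely
\begin{equation}\label{eq:split}
\bar N(\alpha)=\bar N(\mathcal B)+\bar N(\mathcal S)+\ib(\mathcal S,\mathcal B_1)+\ib(\mathcal S,\mathcal B_2).
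\end{equation}
We show that each of the last three terms is $o_P(s_T)$, using a separate coupling for each.

Let $\sigma_j$ be the $j$th gap, and for $j\le k$ let $\beta_j$ be the half block that follows it. The intervals $\sigma_j\cup\beta_j$ and $\sigma_{k+1}$ are at mutual distance at least $B/2\ge L$. By Proposition \ref{prop:couple}, we may treat the arcs over them as independent. Three applications of Proposition \ref{prop:diag} give
\[
\sum_{j\le k}\ib(\sigma_j,\beta_j)=\sum_{j\le k}\big(\bar N(\sigma_j\cup\beta_j)-\bar N(\sigma_j)-\bar N(\beta_j)\big)=o_P(s_T).
\]
By \eqref{eq:center}, with probability $1-o(1)$ the sum $\sum_{j\ne l}\ib(\sigma_j,\beta_l)$ differs by $O(T^2/y_2)=o(T)$ from $\sum_{j\ne l}(i^{y_2})^\circ(\sigma_j,\beta_l)$. By orthogonality and Lemma \ref{lem:var}, the latter has second moment at most
\[
Ck^2LB\log^3T\le CT^2/\log T .
\]
Thus $\ib(\mathcal S,\mathcal B_1)=o_P(s_T)$. The same argument applies to $\mathcal B_2$, with each gap joined to the preceding half block. For $\bar N(\mathcal S)$, the terms involving two different gaps are bounded in the same way. The remaining terms sum to $O(kL|\mu_T|)+o_P(s_T)=o_P(s_T)$ by Proposition \ref{prop:diag}.

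Finally, apply Proposition \ref{prop:couple} to $\{0\}$, the $k$ blocks, and $\{T\}$. It gives independent random arcs $\alpha_1,\dots,\alpha_k$ and two further independent vectors that approximate $\dot\alpha(0)$ and $\dot\alpha(T)$. Since $kB\mu_T=T\mu_T+o(T)$, equation \eqref{eq:split} and Proposition \ref{prop:diag} yield
\[
\bar N(\alpha)=T\mu_T+\sum_{j<l}\ib(\alpha_j,\alpha_l)+o_P(s_T).
\]
The theorem follows from Proposition \ref{prop:compact} if $n=0$, and from Proposition \ref{prop:cusp} if $n\ge1$.
\end{proof}

\section{Closed geodesics}\label{sec:closed}

It remains to pass from arcs to closed geodesics. Fix $0<\epsilon<1$. Choose a vector $w$ from the normalized length measure on the union of the oriented primitive closed geodesics with length in $(T-\epsilon,T]$. Let $\gamma$ be the closed geodesic of $w$, and $\ell$ its length. The law of $\gamma$ is within $O(1/T)$ of the uniform law on this set, in total variation.

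Choose $y\in[-\epsilon,\epsilon]$ and $x\in[-\epsilon e^{-T},\epsilon e^{-T}]$ uniformly and independently, and put $v=wu_y^-u_x^+$. Let $m_T$ be the law of $v$, and let $\alpha_v$ be the arc of length $T$ starting at $v$.

\begin{Lemma}\label{lem:tube}
Under $m_T$ we have $Z(\alpha_v)\Rightarrow Z_\infty$. Moreover, if Borel sets $A_T$ satisfy $m(A_T)\to0$, then $m_T(A_T)\to0$.
\end{Lemma}

\begin{proof}
Normalize Haar measure to be $dt\,dy\,dx$ in the coordinates $a_tu_y^-u_x^+$, and let $V$ be the volume of $\Gamma\backslash G$. The density of $m_T$ with respect to $m$ is a constant $\vartheta_T$ times the number of representations $v=wu_y^-u_x^+$ as above. By \eqref{eq:pgt},
\[
\vartheta_T\to\vartheta:=\frac{V}{4\epsilon^2(1-e^{-\epsilon})}.
\]

Fix a lift $\tilde v$. A representation determines a primitive element $h\in\Gamma$ with $h\tilde w=\tilde wa_\ell$. This equation is equivalent to
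\[
\tilde v^{-1}h^{-1}\tilde va_T=u^+_{-x}\,u^-_{-y(1-e^{-\ell})}\,a_{T-\ell}\,u^+_{xe^T}.
\]
Regard the right side as a function of $(y,\tau,x')=(y,T-\ell,xe^T)$. As $T\to\infty$ it converges, in $C^1$ on compact sets, to the open embedding $u^-_{-y}a_\tau u^+_{x'}$. Let $\Omega_T$ and $\Omega$ be the images of $[-\epsilon,\epsilon]\times[0,\epsilon)\times[-\epsilon,\epsilon]$ under the function and under its limit. For large $T$ the function is injective on this box, and $\Omega_T\triangle\Omega$ lies in any given neighborhood of $\partial\Omega$. The set $\Omega$ has Haar measure $4\epsilon^2(1-e^{-\epsilon})$, and its boundary is null.

Allowing nonprimitive $h$ adds total mass $o(1)$, because the nonprimitive classes of length at most $T$ have $\sum\ell_0=O(Te^{T/2})$. So, up to $o(1)$ in total variation,
\[
dm_T(v)=\vartheta_T\,F_T(v,va_T)\,dm(v),\qquad F_T(v,v')=\#\{h\in\Gamma:\tilde v^{-1}h\tilde v'\in\Omega_T\}.
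\]
Bound $\mathbf 1_{\Omega_T}$ above and below by fixed functions in $C_c(G)$ whose integrals are close to the measure of $\Omega$. Since $\vartheta\operatorname{Haar}(\Omega)/V=1$, Theorem \ref{thm:arc} gives
\[
\int\chi(v)f(Z(\alpha_v))\,dm_T(v)\to\int\chi\,dm\cdot\E f(Z_\infty)
\]
for all nonnegative $\chi\in C_c(T_1(X))$ and all nonnegative bounded continuous $f$.

The case $f=1$ shows that $m_T\to m$, so no mass escapes into the cusps. Letting $\chi$ increase to $1$ proves the first statement. The second follows because $F_T(v,va_T)$ is uniformly bounded for $v$ in a compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lift $\alpha_v$, and lift one period of $\gamma$ starting at $w$. The corresponding endpoints of these lifts are within $3\epsilon$ of each other. Almost surely the base point of $w$ is not a self-intersection of $\gamma$. Lemma \ref{lem:stable} gives
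\[
|N(\gamma)-N(\alpha_v)|\le\sum_z\#\{h\in\Gamma:d(hz,\tilde\alpha_v)\le6\epsilon\},
\]
where $z$ runs over the two endpoints of $\tilde\alpha_v$.

Let $\varphi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,7\epsilon]$, and zero beyond $8\epsilon$. Put $f_z=\sum_{h\in\Gamma}\varphi(d(hz,\cdot))$. This is a function on $X$ with integral $O(\epsilon^2)$, and the count for $z$ above is at most
\[
\frac1\epsilon\int_0^Tf_z(\alpha_v(t))\,dt .
\]
As $z$ ranges over a compact subset of $X$, the functions $f_z$ form a compact family in the uniform norm. So the ergodic theorem holds uniformly over this family. Under $m$, both endpoints are uniformly distributed on $X$. Hence the last expression is at most $C\epsilon T$ for both endpoints, with $m$-probability tending to $1$. Here $C$ does not depend on $\epsilon$. By Lemma \ref{lem:tube}, the same holds with $m_T$-probability tending to $1$.

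We also have $|T^2-\ell^2|\le2\epsilon T$, and $Z(\alpha_v)$ is tight. Therefore $|Z(\gamma)-Z(\alpha_v)|\le C\epsilon$ with probability tending to $1$. By Lemma \ref{lem:tube}, the law of $Z(\gamma)$ is within $C\epsilon+o(1)$ of that of $Z_\infty$ in the Prokhorov metric.

Now split $\mathcal G_T$ by length into the windows $(T-(j+1)\epsilon,T-j\epsilon]$, $j\ge0$. Orientations do not affect proportions. By \eqref{eq:pgt}, the proportion in the $j$th window tends to $e^{-j\epsilon}(1-e^{-\epsilon})$, and the preceding estimate applies to each fixed $j$. So for $\gamma$ uniform in $\mathcal G_T$, the law of $(Z(\gamma),T-\ell)$ is within $C\epsilon+o(1)$ of that of the independent pair $(Z_\infty,\mathbf e)$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The moment generating function of $\Psi_X$ is finite near $0$. For $r\ge2$, the $r$th cumulant is
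\[
2^{r-1}(r-1)!\sum_{\lambda\in\Lambda_X}\lambda^{-r}.
\]
The fourth cumulant is positive, and subtracting $\mathbf e$ increases it. So neither law is Gaussian. The formula for the variance follows from
\[
\sum_{q=2,4,\dots}\frac{2q-1}{q^2(q-1)^2}=\sum_{q=2,4,\dots}\Big(\frac1{(q-1)^2}-\frac1{q^2}\Big)=\frac{\pi^2}{12}.
\]
The cumulants determine the Taylor series at $0$ of the meromorphic function $\sum_{\lambda\in\Lambda_X}\frac1{\lambda(\lambda-z)}$. Its positive poles and their residues give the Laplace spectrum with multiplicities. Conversely, isospectral compact hyperbolic surfaces have the same genus and, by Huber's theorem \cite[Ch.~9]{Bus}, the same length spectrum. They therefore have the same $\Lambda_X$ and $c_X$.
\end{proof}

\end{document}
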